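\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\bW}{\overline{\mathcal W}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Non-equilibrium fluctuations of Brownian particles]{Non-equilibrium fluctuations of interacting Brownian particles via conditional densities and relative entropy}
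\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Brownian particles at positive density, coupled by a smooth repulsive pair potential of finite range and started away from equilibrium. In dimensions $d\le 3$ we prove that the density fluctuations around the hydrodynamic limit converge to the Gaussian process predicted by fluctuating hydrodynamics. This holds on every finite time interval, for every smooth profile in the classical range of convergence of the Mayer series.

The main step, valid in every dimension, is a bound $L^{(d-2)_++o(1)}$ on the relative entropy with respect to the local Gibbs measure in a box of side $L$. We obtain it from a transport inequality for the conditional law of one particle given all the others, applied on random cubes where the conditional density is bounded from both sides.
\end{abstract}

\maketitle

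\section{Introduction}

The subject of this paper is the particle system
\begin{equation}\label{system}
dX^i_t=-L^2\sum_{j\ne i}\nabla V(X^i_t-X^j_t)\,dt+\sqrt2\,L\,dB^i_t
\end{equation}
on the torus $\T_L=(\R/L\mathbb Z)^d$. The $B^i$ are independent Brownian motions, $V$ is a fixed potential of finite range, and the number of particles is of order $L^d$. As $L\to\infty$, the density of the points $X^i_t/L$ should follow the equation
\begin{equation}\label{hydro}
\partial_t\rho=\Delta P(\rho)
\end{equation}
on the unit torus $\T^d$, where $P$ is the thermodynamic pressure. Fluctuating hydrodynamics \cite[Part II]{SpohnBook} predicts that the deviation from \eqref{hydro} is $L^{-d/2}Y$, where
\begin{equation}\label{spde}
\partial_tY=\Delta\big(P'(\rho)Y\big)-\nabla\cdot\big(\sqrt{2\rho}\,\dot W\big)
\end{equation}
and $\dot W$ is an $\R^d$-valued space-time white noise.

Spohn \cite{Spohn} proved this prediction in 1986 for constant $\rho$, at small activity. Proving such statements for non-constant $\rho$ is a long-standing problem in the theory of hydrodynamic limits, see \cite[Chapter 11]{KL}. For \eqref{system} it has, to our knowledge, remained open in every dimension. Each particle interacts strongly with a few neighbours, so there is no mean field approximation, and the invariant measures are not products. We answer two questions.
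\begin{enumerate}
\item How far is the law of \eqref{system} from local equilibrium? The relative entropy method \cite{Yau} aims at a bound $o(L^d)$. We prove the bound $L^{(d-2)_++o(1)}$ in every dimension.
\item Do the fluctuations converge to \eqref{spde}? We prove that they do for $d=1,2,3$.
\end{enumerate}
The table places these results among some earlier ones.

\begin{center}\small
\begin{tabular}{|l|l|}
\hline
Fluctuations for mean field and moderate interactions & \cite{WZZ}, \cite{DJ}; \cite{Oel}\\ \hline
Non-equilibrium fluctuations on the lattice & $d=1$: \cite{FPV}, \cite{CY}; $d\le3$: \cite{JM}, \cite{JL}\\ \hline
Equilibrium fluctuations for \eqref{system} & \cite{Spohn}; see also \cite{GKLR}\\ \hline
Hydrodynamic limit for \eqref{system}, without a rate & $d=1$: \cite{Var}; $d\ge2$, conditional: \cite{Uch}\\ \hline
Entropy bound and rate for \eqref{system}, all $d$ & Theorem \ref{thmentropy}\\ \hline
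Non-equilibrium fluctuations for \eqref{system}, $d\le3$ & Theorem \ref{thmfluct}\\ \hline
\end{tabular}
\end{center}

The following notation is used throughout. Let $\Omega_n$ be the set of unordered $n$-tuples in $\T_L$, and let $\Omega=\bigcup_{n\ge0}\Omega_n$, with the measure $d\omega=\sum_n\frac1{n!}dx_1\cdots dx_n$. We write $|\omega|$ for the number of points of $\omega$, and $\omega\pm x$ for $\omega$ with a point added or removed. For a function $\varphi$ on $\T^d$, put
$$\langle\omega,\varphi\rangle=\sum_{x\in\omega}\varphi(x/L),\qquad U(\omega)=\sum_{i<j}V(x_i-x_j).$$
We denote by $\omega_t$ the configuration of \eqref{system} and by $\mu_t$ its law. The generator is $\cL=L^2\sum_i(\Delta_i-\nabla_iU\cdot\nabla_i)$. Relative entropy is written $H(\cdot\mid\cdot)$.

\subsection{Entropy estimates in every dimension}

The local Gibbs measure with chemical potential $\lambda:\T^d\to\R$ is
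$$\psi_\lambda(d\omega)=Z_\lambda^{-1}e^{\langle\omega,\lambda\rangle-U(\omega)}\,d\omega .$$
Put $J=1-e^{-V}$ and $C_V=\int_{\R^d}J$.

\begin{Assumption}\label{ass}
The potential and the initial profile satisfy the following.
\begin{itemize}
\item $V\in C^\infty(\R^d)$ is even, nonnegative and supported in the unit ball, and $V(0)>0$.
\item $\lambda_0\in C^\infty(\T^d)$, and $z_*:=\max e^{\lambda_0}<1/(eC_V)$.
\end{itemize}
\end{Assumption}

For a constant $\lambda$ with $e^\lambda<1/(eC_V)$, the limit $p(\lambda)=\lim_{L}L^{-d}\log Z_\lambda$ exists and is analytic, and $p',p''>0$; see Section \ref{secmayer}. The pressure is defined by $P(p'(\lambda))=p(\lambda)$. We write $\rho=p'(\lambda)$ and $\chi=p''(\lambda)$, so that $P'(\rho)=\rho/\chi$. Equation \eqref{hydro} then takes the two equivalent forms
\begin{equation}\label{lambdaeq}
\partial_t\rho=\nabla\cdot(\rho\nabla\lambda),\qquad\partial_t\lambda=P'(\rho)\Delta\lambda+|\nabla\lambda|^2 .
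\end{equation}
By the maximum principle and classical parabolic theory \cite{LSU}, there is a global smooth solution $\lambda_t$, with values in the range of $\lambda_0$. We put $\rho_t=p'(\lambda_t)$ and $\psi_t=\psi_{\lambda_t}$.

\begin{theorem}\label{thmentropy}
Let $d\ge1$ and $T>0$, and let Assumption \ref{ass} hold. There are $C$ and $L_0$, depending on $d,V,\lambda_0,T$, such that for $L\ge L_0$ and every initial law with $H_0:=H(\mu_0\mid\psi_0)<\infty$,
\begin{equation}\label{entropybound}
\sup_{t\le T}H(\mu_t\mid\psi_t)\le e^{C\sqrt{\log L}}\big(H_0+L^{(d-2)_+}\big).
\end{equation}
If $\mu_0=\psi_0$, then for every $\varphi\in C^\infty(\T^d)$,
\begin{equation}\label{rate}
\sup_{t\le T}\E\Big|L^{-d}\langle\omega_t,\varphi\rangle-\int\rho_t\varphi\Big|\le C_\varphi\big(L^{-d/2}+e^{C\sqrt{\log L}}L^{-2}\big).
\end{equation}
\end{theorem}

\subsection{Gaussian fluctuations}

The fluctuation field is the random distribution
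$$Y^L_t(\varphi)=L^{-d/2}\Big(\langle\omega_t,\varphi\rangle-L^d\int\rho_t\varphi\Big).$$
For smooth $\varphi$, let $(\varphi^t_s)_{s\le t}$ solve $\partial_s\varphi^t_s+P'(\rho_s)\Delta\varphi^t_s=0$ with $\varphi^t_t=\varphi$. By the solution of \eqref{spde} started from $Y_0$ we mean the continuous process
\begin{equation}\label{mild}
Y_t(\varphi)=Y_0(\varphi^t_0)+\int_0^t\!\!\int_{\T^d}\sqrt{2\rho_s}\,\nabla\varphi^t_s\cdot W(ds,du),
\end{equation}
where the noise is independent of $Y_0$.

\begin{theorem}\label{thmfluct}
Let $d\le3$ and $T>0$, and let Assumption \ref{ass} hold. Suppose that the initial laws satisfy:
\begin{enumerate}
\item $H_0=O(L^{d/2-\epsilon})$ for some $\epsilon>0$;
\item $\E\,Y_0^L(\varphi)^2\le C\|\varphi\|_\infty^2$ for all smooth $\varphi$, uniformly in $L$;
\item $Y^L_0$ converges in law to some $Y_0$ in $\mathcal D'(\T^d)$.
\end{enumerate}
Then $Y^L$ converges in law, in $C([0,T];\mathcal D'(\T^d))$, to the solution of \eqref{spde} started from $Y_0$.

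The three conditions hold for $\mu_0=\psi_0$. In that case $Y_0$ is centred Gaussian, with $\E\,Y_0(\varphi)^2=\int p''(\lambda_0)\varphi^2$.
\end{theorem}

Both theorems are proved in Section \ref{secdyn}.

\subsubsection{On the assumptions}
The density and the potential stay fixed as $L\to\infty$, and the profile need not be close to a constant. Since $C_V$ is at most the volume of the unit ball, one range of activities is admissible for potentials of every height.

The bound \eqref{entropybound} also covers a fixed number of particles. Indeed, conditioning $\psi_0$ on its most likely value of $|\omega|$ gives $H_0=O(\log L)$, by Chebyshev's inequality. We do not treat dense phases, hard cores, attractive potentials, or fluctuations in dimension $d\ge4$.

\subsubsection{Comparison with earlier work}
Varadhan \cite{Var} derived \eqref{hydro} for $d=1$. Uchiyama \cite{Uch} treated $d\ge2$ under an a priori integrability hypothesis on the empirical density. In the absence of phase transitions, a qualitative limit is within reach of Yau's method, as Tremoulet \cite{Tre} showed for particles with inertia. What is new in Theorem \ref{thmentropy} is therefore the rate.

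The closest earlier work is that of Jara and Menezes \cite{JM}. For a weakly asymmetric exclusion process they proved an entropy bound of order $1$, $\log L$ or $L^{d-2}$, according as $d=1$, $d=2$ or $d\ge3$. They deduced Gaussian fluctuations when this bound is $o(L^{d/2})$, that is, for $d\le3$. We take this strategy from them, together with the Feynman--Kac argument of Section \ref{secBG}. Our Lemma \ref{lemtransport} plays the role of their flow lemma.

Their main estimate relies on bounded occupation variables, a product reference measure, and an expansion in centred monomials. None of these is available for \eqref{system}. The one-dimensional argument of Chang and Yau \cite{CY} uses a logarithmic Sobolev inequality for the conservative dynamics. We need neither such an inequality nor the equivalence of ensembles.

\subsubsection{Main idea of the proof}
Our focus on conditional densities follows that of Han \cite{Han} for singular mean field diffusions. In Lacker's entropy hierarchy \cite{Lacker}, the difficult term is an average against the conditional law of one particle given others. The usual estimate of this term requires exponential moments. Han uses instead an inequality from \cite{BV} of the form
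$$|\langle\nu-\mu,h\rangle|^2\le C\,\langle\nu+\mu,h^2\rangle\,H(\nu\mid\mu),$$
and controls the second moment through two-sided pointwise bounds on the conditional density. He obtains these bounds for divergence-free interactions and nearly uniform data.

We apply an inequality of similar form, with Fisher information in place of entropy, to the law of one particle given \emph{all} the others. This requires three steps.

First, the entropy production has to be written as an average against these conditional laws. We do so with an auxiliary birth and death process, in Lemma \ref{lemrep}.

Second, under $\psi_t$ the conditional density is bounded above but not below, because a crowd of particles can build an arbitrarily high barrier. We therefore condition the particle to lie in a cube of a random dyadic partition. The partition is refined around the places where more than $K\asymp\sqrt{\log L}$ particles gather. On the other cubes the conditional density is constant up to a factor $e^{CK}=L^{o(1)}$. Each crowd creates $O(\log L)$ extra cubes, and it pays for them, since it costs entropy of order $K^2$.

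Third, the remaining terms are quadratic in block averages. We bound them by a concentration estimate that holds for all dyadic partitions at once.

\section{Local Gibbs measures}\label{secgibbs}

In Sections \ref{secgibbs} and \ref{secstatic} the time $t\le T$ is fixed and dropped from the notation, and $\E$ is the expectation under $\psi=\psi_t$. Constants depend only on $d,V,\lambda_0,T$, and $L$ is large. The present section does not use \eqref{lambdaeq}, and it applies equally to constant $\lambda$.

\subsection{Conditional densities}
Given the other particles $\omega$, the position of one particle has density proportional to
$$\pi(x,\omega)=e^{\lambda(x/L)}\prod_{y\in\omega}\big(1-J(x-y)\big)\le z_* .$$
The definition of $\psi$ gives the Georgii--Nguyen--Zessin formula \cite{NZ}:
\begin{equation}\label{gnz}
\E\sum_{x\in\omega}h(x,\omega-x)=\E\int\pi(x,\omega)h(x,\omega)\,dx .
\end{equation}
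Hence the intensity of $\psi$ is $r(x)=\E\,\pi(x,\cdot)\le z_*$. Put $\alpha=z_*C_V<1$. Since $\prod(1-J)\ge1-\sum J$, we also have
\begin{equation}\label{rlower}
r(x)\ge(1-\alpha)\min e^{\lambda}\ge 1/C .
\end{equation}
Define
$$D_xG(\omega)=G(\omega+x)-G(\omega),\qquad \delta(h)(\omega)=\sum_{x\in\omega}h(x,\omega-x)-\int\pi(x,\omega)h(x,\omega)\,dx .$$
Then \eqref{gnz} yields
\begin{equation}\label{ibp}
\E[G\,\delta(h)]=\E\int\pi(x,\cdot)\,h(x,\cdot)\,D_xG\,dx .
\end{equation}

\subsection{A representation formula and a concentration inequality}
The next lemma is the generator approach to Stein's method \cite{BB,SS}, followed by the covariance argument of \cite{BGH}. For a bounded symmetric kernel $k\ge0$, write $\|k\|=\sup_x\int k(x,y)\,dy$.

\begin{lemma}\label{lemrep}
Suppose that $|D_xG(\omega)|\le s(x)$ for all $x$ and $\omega$, with $s$ bounded. Then there is a function $h(x,\omega)$ such that:
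\begin{enumerate}
\item $G-\E G=\delta(h)$ and $|h|\le C\|s\|_\infty$;
\item $\Var G\le C\|s\|_2^2$ and $\log\E e^{G-\E G}\le Ce^{\|s\|_\infty}\|s\|_2^2$;
\item if $|D_xD_yG|\le k_0(x,y)$, then $|D_yh(x,\cdot)|\le k(x,y)$ for a symmetric kernel with $\|k\|\le C(\|k_0\|+\|s\|_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the process in which each point dies at rate $1$ and points are born with intensity $\pi(y,\omega)\,dy$. Its generator is $\cG G=-\delta(DG)$. It does not explode, and $\psi$ is reversible for it by \eqref{gnz}. Put $G_\tau=e^{\tau\cG}G$.

Run the process from $\omega$ and from $\omega+x$, with the same death clocks and the same births proposed at intensity $z_*$. The two copies can differ only at $x$ and at proposed points. Thus $D_xG_\tau(\omega)$ is bounded in $(x,\omega)$, locally uniformly in $\tau$.

Let $\cG^x$ and $\cG^{xx'}$ be the generators with birth intensities $\pi(y,\omega+x)$ and $\pi(y,\omega+x+x')$. Since $D_x\pi(y,\cdot)=-J(x-y)\pi(y,\cdot)$, we find
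\begin{equation}\label{first}
\partial_\tau D_xG_\tau=(\cG^x-1)D_xG_\tau-\int\pi(y,\omega)J(x-y)D_yG_\tau\,dy .
\end{equation}
A second difference gives
\begin{equation}\label{second}
\begin{aligned}
\partial_\tau D_xD_{x'}G_\tau={}&(\cG^{xx'}-2)D_xD_{x'}G_\tau+\int\pi(y,\omega)J(x-y)J(x'-y)D_yG_\tau\,dy\\
&-\int\pi(y,\omega+x')J(x-y)D_yD_{x'}G_\tau\,dy\\
&-\int\pi(y,\omega+x)J(x'-y)D_xD_yG_\tau\,dy .
\end{aligned}
\end{equation}
Let $S_\tau$ be the semigroup on $\T_L$ generated by $s\mapsto z_*J*s-s$. It is the convolution with a positive even measure of mass $e^{-(1-\alpha)\tau}$. The semigroups of $\cG^x$ and $\cG^{xx'}$ contract the supremum norm. Iterating Duhamel's formula in \eqref{first} and \eqref{second} therefore gives $|D_xG_\tau|\le S_\tau s(x)$ and $|D_xD_{x'}G_\tau|\le k_\tau(x,x')$, where
\begin{gather*}
k_\tau=(S_\tau\otimes S_\tau)k_0+\int_0^\tau(S_{\tau-\tau'}\otimes S_{\tau-\tau'})j_{\tau'}\,d\tau',\\
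j_\tau(x,x')=z_*\int J(x-y)J(x'-y)S_\tau s(y)\,dy .
\end{gather*}
In particular, $\|k_\tau\|\le Ce^{-(1-\alpha)\tau}(\|k_0\|+\|s\|_\infty)$.

Set $h(x,\cdot)=\int_0^\infty D_xG_\tau\,d\tau$. We have $|G_\tau(\omega)-G_\tau(\emptyset)|\le|\omega|\,\|S_\tau s\|_\infty$ and $\E G_\tau=\E G$, so $G_\tau\to\E G$ pointwise. Integrating $\partial_\tau G_\tau=-\delta(DG_\tau)$ proves (1). Part (3) holds with $k=\int_0^\infty k_\tau\,d\tau$.

Finally, $|h(x,\cdot)|\le\bar s(x):=\int_0^\infty S_\tau s(x)\,d\tau$, and $\|\bar s\|_2\le C\|s\|_2$. The variance bound follows from \eqref{ibp}. For $0\le\beta\le1$, the same identity gives
$$\E\big[(G-\E G)e^{\beta G}\big]\le z_*\E[e^{\beta G}]\int\bar s\,(e^{\beta s}-1)\le Ce^{\|s\|_\infty}\|s\|_2^2\,\E[e^{\beta G}].$$
Divide by $\E[e^{\beta G}]$ and integrate in $\beta$.
\end{proof}

\subsection{Local thermodynamics}\label{secmayer}
We recall the Mayer expansion for nonnegative potentials; see \cite{Pen} and \cite[Chapter 4]{Ruelle}. Let $u_n(x_1,\dots,x_n)$ be the sum, over connected graphs on $\{1,\dots,n\}$, of the product of $-J(x_i-x_j)$ over the edges. Then
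$$\int|u_n|\,dx_2\cdots dx_n\le n^{n-2}C_V^{n-1},\qquad
\log Z_\lambda=\sum_{n\ge1}\frac1{n!}\int_{\T_L^n}u_n\prod_{i=1}^ne^{\lambda(x_i/L)}\,dx_i ,$$
and the series converges geometrically when $\sup|e^\lambda|<1/(eC_V)$. In particular, $p(\lambda)=\sum_nb_ne^{n\lambda}$ with $b_n=\frac1{n!}\int_{\R^{d(n-1)}}u_n(0,\cdot)$.

We have $p'>0$ by \eqref{rlower}. Next, \eqref{ibp} gives $\Cov(|\omega|,\delta(1))=\int r\ge L^d/C$, while $\Var\delta(1)\le CL^d$ by Lemma \ref{lemrep}. Hence $\Var|\omega|\ge L^d/C$, and $p''>0$.

Define $\cC[\theta]$ by $\Cov(\langle\omega,\theta\rangle,\langle\omega,\theta'\rangle)=\int\cC[\theta](x)\theta'(x/L)\,dx$ for all $\theta'$.

\begin{lemma}\label{lemlocal}
We have $L\nabla r=\cC[\nabla\lambda]$ and, uniformly in $x$,
$$r(x)=\rho(x/L)+O(L^{-2}),\qquad\cC[\theta](x)=(\chi\theta)(x/L)+O\big(\|\theta\|_{C^1}L^{-1}\big).$$
In particular, $|\nabla r|\le C/L$.
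\end{lemma}

\begin{proof}
Differentiating $\log Z_\lambda$ in $\lambda$ gives
$$r(x_1)=\sum_{n\ge1}\frac1{(n-1)!}\int u_n\,e^{\sum_i\lambda(x_i/L)}\,dx_2\cdots dx_n .$$
The function $\cC[\theta]$ is given by the same series with the extra factor $\sum_i\theta(x_i/L)$. The identity for $\nabla r$ follows because $u_n$ is translation invariant.

The terms with $n\ge L/4$ are exponentially small in $L$. In the others we have $|x_i-x_1|\le n$, so we may integrate over $\R^d$ and expand around $x_i=x_1$. The leading terms sum to $p'(\lambda)$ and $p''(\lambda)\theta$. For $r$, the first order term vanishes, since $u_n$ is unchanged when all the $x_i-x_1$ change sign. The remainders carry only polynomial factors in $n$.
\end{proof}

\subsection{Crowded cells}
The dyadic cubes are obtained from $[0,L)^d$ by repeated bisection, stopped at the side length lying in $[1,2)$. The smallest ones are called \emph{cells}. Write $\ell(Q)$ for the side of a cube $Q$, and $n(Q)$ for the number of points in it. For a cell $A$, let $A^+$ be the union of $A$ and its $3^d-1$ neighbours on the torus.

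Put $K=\kappa\sqrt{\log L}$, where $\kappa\ge1$ is fixed in the next lemma. A cell $A$ is \emph{crowded} if $n(A^+)>K$. Define
$$\cN=\sum_An(A)^2\,\one\{n(A)>K'\},\qquad K'=3^{-d-1}K .$$
By considering the fullest cell of each $A^+$, we see that
\begin{equation}\label{crowd}
\sum_A\big(n(A^+)+1\big)^2\,\one\{n(A^+)>K-1\}\le C\cN .
\end{equation}
Since $V$ is bounded and has range at most $1$,
\begin{equation}\label{twosided}
e^{-CK}\le\pi(x,\omega)\le z_*\qquad\text{if the cell of $x$ is not crowded in $\omega$.}
\end{equation}

\begin{lemma}\label{lemcrowd}
There are $\gamma>0$ and $\kappa\ge1$ such that $\E e^{\gamma\cN}\le1+1/L$. In particular, $\E\cN\le C/L$.
\end{lemma}

\begin{proof}
Cut a cell into a fixed number $q$ of pieces, so small that $V(x-y)\ge V(0)/2$ whenever $x$ and $y$ lie in the same piece. Then $m$ points in the cell have mutual energy at least $\frac14V(0)(m^2/q-m)$.

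Let $\mathcal S$ be a set of cells. We drop all other interactions involving the points in these cells, which is allowed because $V\ge0$. The partition function of the complement is at most $Z_\lambda$. Hence, for some $\gamma>0$,
$$\psi\big(n(A)=m_A\text{ for all }A\in\mathcal S\big)\le\prod_{A\in\mathcal S}Ce^{-2\gamma m_A^2}.$$
Expanding $\prod_A(1+e^{\gamma n(A)^2}\one\{n(A)>K'\})$ gives $\E e^{\gamma\cN}\le(1+Ce^{-\gamma K'^2})^{L^d}$. It remains to take $\kappa$ large.
\end{proof}

\section{The main functional inequality}\label{secstatic}

Let $\mathcal K$ be the set of smooth $\varphi$ with $\|\varphi\|_{C^3}\le1+\sup_{t\le T}\|\lambda_t\|_{C^3}$. For $\varphi\in\mathcal K$, put
$$\cW[\varphi]=\cL\langle\omega,\varphi\rangle-\langle\omega,P'(\rho)\Delta\varphi\rangle,\qquad\bW[\varphi]=\cW[\varphi]-\E\,\cW[\varphi].$$
This quantity governs both the entropy production and the error in the linearized equation.

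We call $g$ \emph{admissible} if it is smooth and positive on one $\Omega_n$ and vanishes elsewhere. Its Fisher information is
\begin{equation}\label{fisher}
I(g)=L^2\,\E\sum_i\frac{|\nabla_ig|^2}{g}=L^2\,\E\int\pi(x,\omega)\frac{|\nabla_xg(\omega+x)|^2}{g(\omega+x)}\,dx ,
\end{equation}
with the convention $0/0=0$. The second expression comes from \eqref{gnz}.

\begin{proposition}\label{propmain}
For each $\varphi\in\mathcal K$ there is a function $\cR[\varphi]\ge0$, bounded on each $\Omega_n$, with the following two properties. For every admissible $g$,
\begin{equation}\label{main1}
\big|\E[g\,\bW[\varphi]]\big|\le\tfrac18I(g)+\E[g\,\cR[\varphi]].
\end{equation}
For every probability measure $\mu$ on $\Omega$,
\begin{equation}\label{main2}
\int\cR[\varphi]\,d\mu\le CK\,H(\mu\mid\psi)+e^{CK}L^{(d-2)_+}.
\end{equation}
\end{proposition}

The function constructed below is jointly measurable in $(t,\omega)$ when $\varphi$ depends continuously on $t$. We fix $\varphi$ and omit it from the notation.

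\subsection{Reduction to conditional laws}

\begin{lemma}\label{lemh}
There are a function $h(x,\omega)$ and a symmetric kernel $k$, with $|h|\le C$ and $\|k\|\le C$, such that
\begin{equation}\label{Wh}
|\bW-K\delta(h)|\le C(\cN+1),
\end{equation}
and such that $a:=\pi h$ satisfies
\begin{equation}\label{aprop}
|D_ya(x,\cdot)|+|D_y\pi(x,\cdot)|\le k(x,y),\qquad|\E\,a(x,\cdot)|\le C/L\quad\text{for a.e. }x .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: truncation.} Since $\nabla V$ is odd,
$$\cW=\langle\omega,(1-P'(\rho))\Delta\varphi\rangle+\sum_Aw_A,\qquad w_A=\sum_{x\in\omega\cap A}\ \sum_{y\in\omega-x}w(x,y),$$
where $w(x,y)=-\frac L2\nabla V(x-y)\cdot(\nabla\varphi(x/L)-\nabla\varphi(y/L))$. We have $|w|\le C\one\{|x-y|\le1\}$.

Define $\cW^K$ by multiplying each $w_A$ by $\min\{1,(2-n(A^+)/K)_+\}$. Adding a point $x$ changes this product only if $x\in A^+$ and $n(A^+)<2K$, and then by at most $CK$. Thus $G=\cW^K/K$ satisfies
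$$|D_xG|\le C,\qquad|D_xD_yG|\le C\one\{|x-y|\le C\}.$$
Let $h$ be given by Lemma \ref{lemrep} for this $G$. The first bound in \eqref{aprop} follows from part (3) of that lemma and from $|D_y\pi(x,\cdot)|\le z_*J(x-y)$. By \eqref{crowd},
\begin{equation}\label{trunc}
|\cW-\cW^K|(\omega)+|\cW-\cW^K|(\omega+x)\le C\cN(\omega).
\end{equation}
Together with $\E\cN\le C/L$, this proves \eqref{Wh}.

\emph{Step 2: the mean of $a$.} For $F$ of polynomial growth in $|\omega|$, formula \eqref{gnz} gives
$$\Cov(F,\langle\omega,\theta\rangle)=\int m_F(x)\theta(x/L)\,dx,\qquad m_F(x)=\E[\pi(x,\omega)F(\omega+x)]-r(x)\E F .$$
Comparing with \eqref{ibp}, we get $K\,\E a(x,\cdot)=m_{\cW^K}(x)$ for a.e. $x$. By \eqref{trunc}, $|m_{\cW^K}-m_\cW|\le C\E\cN\le C/L$. It remains to bound $m_\cW$.

Integration by parts gives $\E\,\cL\langle\omega,\varphi\rangle=-\E\langle\omega,\nabla\varphi\cdot\nabla\lambda\rangle$, for every smooth $\lambda$. Differentiating this identity in $\lambda$ in the direction $\theta$, we obtain
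$$\Cov\big(\cL\langle\omega,\varphi\rangle,\langle\omega,\theta\rangle\big)=-\int r(x)(\nabla\varphi\cdot\nabla\theta)(x/L)\,dx-\Cov\big(\langle\omega,\nabla\varphi\cdot\nabla\lambda\rangle,\langle\omega,\theta\rangle\big).$$
Integrate by parts in $x$ and use $L\nabla r=\cC[\nabla\lambda]$. With the derivatives of $\varphi$ evaluated at $x/L$, this gives
$$m_\cW=r\Delta\varphi+\cC[\nabla\lambda]\cdot\nabla\varphi-\cC[\nabla\varphi\cdot\nabla\lambda]-\cC[P'(\rho)\Delta\varphi].$$
By Lemma \ref{lemlocal}, the right side equals $(\rho-\chi P'(\rho))\Delta\varphi+O(1/L)$, which is $O(1/L)$.
\end{proof}

\subsection{Block averages}
Write $(f)_Q$ for the average of $f$ over $x\in Q$, and put $\Upsilon(y)=\min(|y|,y^2)$. For a dyadic cube $Q$, define the random variables
\begin{gather*}
\sigma_Q=|(a-\E a)_Q|+|(\pi-r)_Q|,\qquad s_Q=\frac{n(Q)}{|Q|}-(r)_Q,\\
\xi_Q=|Q|\big(\sigma_Q^2+\Upsilon(s_Q)\big),\qquad h_Q=\frac{(a)_Q}{(\pi)_Q}.
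\end{gather*}
Thus $h_Q$ is the mean of $h$ under the law of one particle, given the others and given that it lies in $Q$. Both $\sigma_Q$ and $h_Q$ are bounded by a constant. Moreover,
\begin{equation}\label{hQ}
|D_y\sigma_Q|\le\frac C{|Q|},\qquad|h_Q|\le C\Big(\sigma_Q+\frac1L\Big),\qquad|h_Q(\omega-y)-h_Q(\omega)|\le C\Big(\frac1{|Q|}+\sigma_Q(\omega)^2\Big).
\end{equation}
The first bound follows from \eqref{aprop}. For the second, write $(r)_Qh_Q=(a)_Q-h_Q(\pi-r)_Q$ and use \eqref{rlower} and \eqref{aprop}. For the third, mark by a prime the quantities evaluated at $\omega-y$. Then
$$(\pi)_Q(h_Q'-h_Q)=(a'-a)_Q-h'_Q(\pi'-\pi)_Q=O(1/|Q|).$$
This suffices when $\sigma_Q\le\frac12\min r$. In the opposite case, $|h'_Q-h_Q|\le C\le C'\sigma_Q^2$.

\begin{lemma}\label{lemXi}
There are $C_1,\gamma>0$ such that
$$\Xi:=\max_{\cQ}\Big(\sum_{Q\in\cQ}\xi_Q-C_1\#\cQ\Big)_+$$
satisfies $\E e^{\gamma\Xi}\le2$. The maximum is over all partitions $\cQ$ of $\T_L$ into dyadic cubes.
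\end{lemma}

\begin{proof}
Fix $\cQ$, and let $y_Q$ be one of the three families $(a-\E a)_Q$, $(\pi-r)_Q$ and $s_Q$. For $|\theta_Q|\le1$, put $G=\sum_Q\theta_Q|Q|y_Q$ and $\theta=\sum_Q\theta_Q\one_Q$. Then
$$|D_xG|\le s(x):=|\theta(x)|+\int k(x,y)|\theta(y)|\,dy .$$
We have $\|s\|_\infty\le C$, and $\|s\|_2\le C\|\theta\|_2$ by Schur's test. Lemma \ref{lemrep} gives, for some $C_0\ge1$,
\begin{equation}\label{laplace}
\E\exp\Big(\sum_Q\theta_Q|Q|y_Q\Big)\le\exp\Big(C_0\sum_Q\theta_Q^2|Q|\Big).
\end{equation}
For $q\ge1$ and $y\in\R$,
$$\exp\Big(\frac{q\Upsilon(y)}{16C_0}\Big)\le2e^{C_0}\sqrt q\int_{-1}^1e^{q(\theta y-2C_0\theta^2)}\,d\theta .$$
To see this for $y\ge0$, keep only the interval of length $1/(2\sqrt q)$ that starts at $\min(y,1)/(8C_0)$. Multiply these inequalities over $Q\in\cQ$, with $q=|Q|$, and apply \eqref{laplace}. We get
$$\E\exp\Big(\frac1{16C_0}\sum_Q|Q|\Upsilon(y_Q)\Big)\le C^{\#\cQ}.$$
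The first two families are bounded, so for them $y_Q^2\le C\Upsilon(y_Q)$. By H\"older's inequality, $\E\exp(\gamma\sum_Q\xi_Q)\le C^{\#\cQ}$ for some $\gamma>0$.

A partition into $m$ cubes is described by a tree with at most $2m$ vertices, each of which is either a leaf or has $2^d$ children. So there are at most $4^m$ such partitions. Therefore $\E e^{\gamma\Xi}\le1+\sum_{m\ge1}(4Ce^{-\gamma C_1})^m\le2$ when $C_1$ is large.
\end{proof}

\subsection{A transport inequality on one cube}
The following is an $L^1$ form of the multiscale Poincar\'e inequality, see \cite{AKM}.

\begin{lemma}\label{lemtransport}
Let $Q$ be a dyadic cube, and let $b$ be bounded with $\int_Qb=0$. For $u\in C^1$,
$$\Big|\int_Qbu\Big|\le C\int_Q\Theta_b|\nabla u|,\qquad\Theta_b(x)=\|b\|_\infty+\sum_{R\ni x}\ell(R)\max_{R'}|(b)_{R'}-(b)_R| .$$
Here $R$ runs over the dyadic subcubes of $Q$ that are not cells, and $R'$ runs over the children of $R$.
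\end{lemma}

\begin{proof}
Write
$$b=\sum_{A\subset Q}(b-(b)_A)\one_A+\sum_R\sum_{R'}\big((b)_{R'}-(b)_R\big)\one_{R'} .$$
The term indexed by a cube has mean zero on that cube. Apply to each term the Poincar\'e inequality $\int_R|u-(u)_R|\le C\ell(R)\int_R|\nabla u|$.
\end{proof}

We use the lemma with $b=\pi(h-h_Q)$ and $u(x)=g(\omega+x)$. Let $\mu\propto\pi\,dx$ and $\nu\propto u\pi\,dx$ be the conditional laws of one particle in $Q$ under $\psi$ and $g\psi$. The lemma then implies
$$|\langle\nu-\mu,h\rangle|^2\le C\,\big\langle\nu,(\Theta_b/\pi)^2\big\rangle\,\big\langle\nu,|\nabla\log u|^2\big\rangle .$$
This is the inequality announced in the introduction. The first factor on the right will be controlled by \eqref{twosided}.

\subsection{Proof of Proposition \ref{propmain}}

\emph{Step 1: the random partition.} Let $\ell$ be a dyadic side length, to be chosen in Step 2. The constants below do not depend on it. Start from the cubes of side $\ell$, and keep bisecting every cube that contains a crowded cell and is not itself a cell. Call the resulting partition $\cQ(\omega)$.

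Each element of $\cQ(\omega)$ is either a crowded cell or a cube that contains no crowded cell. We call the latter \emph{free}. By \eqref{crowd}, there are at most $C\cN/K^2$ crowded cells. Each of them has at most $C\log L\le CK^2$ ancestors. Hence
\begin{equation}\label{count}
\#\cQ(\omega)\le(L/\ell)^d+C\cN .
\end{equation}
Put $\tilde h(x,\omega)=h_Q(\omega)$ if $x$ lies in a free cube $Q\in\cQ(\omega)$, and $\tilde h(x,\omega)=h(x,\omega)$ otherwise. We treat $\delta(h-\tilde h)$ and $\delta(\tilde h)$ separately.

\emph{Step 2: the part controlled by the Fisher information.} By \eqref{ibp}, and since $\int_Q\pi(h-h_Q)=0$,
\begin{equation}\label{step2}
\E[g\,\delta(h-\tilde h)]=\E\sum_{Q\text{ free}}\int_Q\pi(x,\omega)\big(h(x,\omega)-h_Q(\omega)\big)g(\omega+x)\,dx .
\end{equation}
Take a free cube $Q$ and $b=a-h_Q\pi$. Let $\sigma_R^*$ be the maximum of $\sigma_{R'}$ over the children of $R$, so that $\sigma_R\le\sigma_R^*$. From $|\E a|\le C/L$ and $|\nabla r|\le C/L$ we get
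$$|(b)_{R'}-(b)_R|\le C\big(\sigma_R^*+1/L+|h_Q|\,\ell(R)/L\big).$$
By \eqref{hQ}, the last term contributes at most $C\ell(Q)^2|h_Q|/L\le C(\ell(Q)\sigma_Q+1)$ to $\Theta_b$. Consequently $\Theta_b\le C\Theta$ on $Q$, where
$$\Theta(x,\omega)=1+\sum_{R\ni x}\ell(R)\,\sigma_R^*(\omega).$$
Here the sum is over all dyadic cubes of side at most $\ell$ that are not cells.

Apply Lemma \ref{lemtransport} in \eqref{step2}. Then use Young's inequality, \eqref{fisher} and \eqref{gnz}. This gives
$$K\big|\E[g\,\delta(h-\tilde h)]\big|\le\tfrac18I(g)+\E[g\,\Sigma],\qquad\Sigma=\frac{CK^2}{L^2}\sideset{}{'}\sum_{x\in\omega}\frac{\Theta(x,\omega-x)^2}{\pi(x,\omega-x)^2}.$$
The primed sum is over those $x$ whose cell is not crowded in $\omega-x$.

Each cell contains at most $K+1$ such points, and \eqref{twosided} applies to them. The function $\Theta(\cdot,\omega)$ is constant on cells, and $\Theta(x,\omega-x)\le\Theta(x,\omega)+C\log L$ by \eqref{hQ}. We use the Cauchy--Schwarz inequality over the $O(\log L)$ scales, and absorb powers of $\log L$ into $e^{CK}$. The result is
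$$\Sigma\le e^{CK}L^{-2}\Big(L^d+\sum_{Q:\,\ell(Q)\le\ell}\ell(Q)^2\,\xi_Q\Big).$$
The cubes of a given side $\ell'$ form a partition, so the sum of their $\xi_Q$ is at most $\Xi+C_1(L/\ell')^d$. Summing over dyadic $\ell'\le\ell$, we obtain
$$\Sigma\le e^{C_2K}\big((\ell/L)^2\,\Xi+L^{(d-2)_+}\big).$$
We now let $\ell$ be the largest dyadic side length not exceeding $Le^{-C_2K/2}$. Then
\begin{equation}\label{Sigma}
\Sigma\le\Xi+e^{CK}L^{(d-2)_+},\qquad(L/\ell)^d\le e^{CK}.
\end{equation}

\emph{Step 3: the quadratic part.} We bound $\delta(\tilde h)$ pointwise. By \eqref{crowd}, at most $C\cN$ points of $\omega$ lie in some $A^+$ with $A$ crowded, and the crowded cells have total volume at most $C\cN$. For every other point $x\in\omega$ we have $\cQ(\omega-x)=\cQ(\omega)$. Since $\tilde h$ and all the $h_Q$ are bounded,
$$\delta(\tilde h)=\sum_{Q\text{ free}}\Big[h_Q\Big(n(Q)-\int_Q\pi\Big)+\sum_{x\in\omega\cap Q}\big(h_Q(\omega-x)-h_Q(\omega)\big)\Big]+O(\cN).$$
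For bounded $\sigma\ge0$ we have $\sigma|s|\le C(\sigma^2+\Upsilon(s))$. By \eqref{hQ}, the first term in the bracket is thus at most
$$C|Q|(\sigma_Q+1/L)(|s_Q|+\sigma_Q)\le C\big(\xi_Q+|Q|L^{-2}\big)$$
in absolute value. Next, $n(Q)\le C|Q|(1+\Upsilon(s_Q))$. By \eqref{hQ} again, the second term is at most
$$C\big(1+\Upsilon(s_Q)\big)\big(1+|Q|\sigma_Q^2\big)\le C(1+\xi_Q).$$
Sum over $Q$, and use the definition of $\Xi$ together with \eqref{count} and \eqref{Sigma}:
\begin{equation}\label{step3}
|\delta(\tilde h)|\le C\big(\Xi+\cN+L^{d-2}+e^{CK}\big).
\end{equation}

\emph{Step 4: conclusion.} By \eqref{Wh}, \eqref{Sigma} and \eqref{step3}, inequality \eqref{main1} holds with
$$\cR=CK(\Xi+\cN)+e^{CK}L^{(d-2)_+}.$$
Lemmas \ref{lemcrowd} and \ref{lemXi} give $\E e^{\gamma(\Xi+\cN)}\le2$ for some $\gamma>0$. The entropy inequality
\begin{equation}\label{entineq}
\int G\,d\mu\le H(\mu\mid\psi)+\log\E e^G ,
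\end{equation}
applied to $G=\gamma(\Xi+\cN)$, yields \eqref{main2}. \qed

\section{Entropy and fluctuations along the dynamics}\label{secdyn}

We restore the time index in $\bW_t$, $\cR_t$ and $I_t$. From now on, $\E$ is the expectation for the process \eqref{system}. We identify measures on $\Omega$ with their densities, and write $\cL^\dagger$ for the adjoint of $\cL$ with respect to $d\omega$. Put
$$\mathcal E_L=e^{CK}\big(H_0+L^{(d-2)_+}\big),$$
where $C$ may increase from line to line.

\subsection{The entropy bound}
Since $\cL^\dagger(e^{-U}f)=e^{-U}\cL f$, we have
$$\frac{\cL^\dagger\psi_t-\partial_t\psi_t}{\psi_t}=\cL\langle\omega,\lambda_t\rangle+\langle\omega,|\nabla\lambda_t|^2-\partial_t\lambda_t\rangle+\partial_t\log Z_{\lambda_t}.$$
By \eqref{lambdaeq}, the right side equals $\cW_t[\lambda_t]$ plus a constant. The left side has mean zero under $\psi_t$. Therefore
\begin{equation}\label{yau}
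\cL^\dagger\psi_t-\partial_t\psi_t=\bW_t[\lambda_t]\,\psi_t .
\end{equation}

The dynamics preserves each $\Omega_n$, where it is a smooth elliptic diffusion on a compact space. If $\mu_0(\Omega_n)>0$, then $g_t=\one_{\Omega_n}\mu_t/\psi_t$ is admissible for $t>0$. By \eqref{yau} and \eqref{main1},
$$\frac d{dt}\int g_t\log g_t\,d\psi_t=-I_t(g_t)+\int g_t\bW_t[\lambda_t]\,d\psi_t\le\int_{\Omega_n}\cR_t[\lambda_t]\,d\mu_t .$$

Let $\psi_*$ be the invariant measure with constant activity $z_*$. The entropy relative to $\psi_*$ is nonincreasing on each $\Omega_n$, and $\log(\psi_t/\psi_*)$ is smooth there. We may therefore integrate the last inequality from time $0$. Moreover, $|\log(\psi_t/\psi_*)|\le C(|\omega|+L^d)$, and $\E|\omega_0|\le H_0+CL^d$ by \eqref{entineq}. So $H(t):=H(\mu_t\mid\psi_t)$ is bounded on $[0,T]$.

Summing over $n$ and using \eqref{main2}, we get
$$H(t)\le H_0+\int_0^t\big(CK\,H(s)+e^{CK}L^{(d-2)_+}\big)\,ds .$$
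Since $K=\kappa\sqrt{\log L}$, Gr\"onwall's lemma proves \eqref{entropybound}.

\subsection{The Boltzmann--Gibbs principle}\label{secBG}

\begin{proposition}\label{propBG}
Let $(\varphi_s)_{s\le T'}$ be a smooth family in $\mathcal K$, with $T'\le T$. Then
$$\E\sup_{t\le T'}\Big|\int_0^t\bW_s[\varphi_s](\omega_s)\,ds\Big|\le\mathcal E_L .$$
\end{proposition}

\begin{proof}
Put $F^\pm_s=\pm\bW_s[\varphi_s]-\cR_s[\varphi_s]-\frac12\cR_s[\lambda_s]$. Start the process from $\psi_0$ for the moment. Fix a sign and an integer $n$, and define $v_t$ by
$$\int Gv_t\,d\psi_t=\E_{\psi_0}\Big[\one_{\Omega_n}(\omega_0)\,G(\omega_t)\exp\int_0^tF_s^\pm(\omega_s)\,ds\Big].$$
The potential $F^\pm$ is bounded on $\Omega_n$. By the Feynman--Kac formula, $v_t\psi_t$ is the solution in $L^2_tH^1$ of $\partial_t(v\psi)=\cL^\dagger(v\psi)+F^\pm v\psi$. The energy identity and \eqref{yau} give, for almost every $t$,
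$$\frac d{dt}\int v_t^2\,d\psi_t=-\tfrac12I_t(v_t^2)+\int v_t^2\big(2F^\pm_t+\bW_t[\lambda_t]\big)\,d\psi_t ,$$
where $I_t(v^2)=4L^2\int\sum_i|\nabla_iv|^2d\psi_t$.

Inequality \eqref{main1} extends by density to $g=v^2$ with $v\in H^1(\Omega_n)$. So the right side is at most $(-\frac12+\frac28+\frac18)I_t(v_t^2)\le0$. Hence $\int v_t^2\,d\psi_t\le\psi_0(\Omega_n)$, and $\int v_t\,d\psi_t\le(\psi_0(\Omega_n)\psi_t(\Omega_n))^{1/2}$. Summing over $n$, we obtain
$$\E_{\psi_0}\exp\int_0^tF^\pm_s(\omega_s)\,ds\le1 .$$

Now start the process from $\mu_0$. The relative entropy of the two path measures is $H_0$. Let $\mathcal T=[0,T']\cap L^{-3d}\mathbb Z$. The entropy inequality on path space gives
$$\E\max_{\pm,\ t\in\mathcal T}\int_0^tF^\pm_s(\omega_s)\,ds\le H_0+\log(2\#\mathcal T).$$
By \eqref{main2} and \eqref{entropybound}, the nonnegative terms $\cR_s$ have expectation at most $\mathcal E_L$. This proves the claim with the supremum restricted to $\mathcal T$.

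Between grid points we use $|\bW_s|\le C(|\omega_0|^2+L^d)$. We have $|\omega|^2\le L^d\sum_An(A)^2\le L^d(K^2L^d+\cN)$, and $\E\cN(\omega_0)\le C(H_0+1)$ by \eqref{entineq}. So an interval of length $L^{-3d}$ contributes at most $C(H_0+1)$.
\end{proof}

\subsection{The linearized equation}
Let $(\varphi_s)$ be a smooth family, and put
$$M_t(\varphi)=\sqrt2\,L^{-d/2}\sum_i\int_0^t\nabla\varphi_s(X_s^i/L)\cdot dB_s^i,\qquad\langle M(\varphi)\rangle_t=2L^{-d}\int_0^t\langle\omega_s,|\nabla\varphi_s|^2\rangle\,ds .$$
By It\^o's formula,
$$d\langle\omega_s,\varphi_s\rangle=\big(\langle\omega_s,\partial_s\varphi_s+P'(\rho_s)\Delta\varphi_s\rangle+\cW_s[\varphi_s]\big)\,ds+L^{d/2}\,dM_s(\varphi).$$
Integration by parts and Lemma \ref{lemlocal} give
$$\int\cW_s[\varphi_s]\,d\psi_s=-L^d\int\rho_s\big(\nabla\varphi_s\cdot\nabla\lambda_s+P'(\rho_s)\Delta\varphi_s\big)+O(L^{d-2}).$$
By \eqref{lambdaeq}, $\frac d{ds}\int\rho_s\varphi_s=\int\rho_s(\partial_s\varphi_s-\nabla\varphi_s\cdot\nabla\lambda_s)$. Combining these identities with Proposition \ref{propBG}, we get
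\begin{equation}\label{linear}
Y^L_t(\varphi_t)=Y_0^L(\varphi_0)+\int_0^tY^L_s\big(\partial_s\varphi_s+P'(\rho_s)\Delta\varphi_s\big)\,ds+M_t(\varphi)+e_t(\varphi),
\end{equation}
where, by linearity in $\varphi$,
\begin{equation}\label{error}
\E\sup_t|e_t(\varphi)|\le L^{-d/2}\,\mathcal E_L\,\sup_s\|\varphi_s\|_{C^3}.
\end{equation}
For a fixed smooth $\varphi$, the functions $\varphi_s^t$ are bounded in $C^3$, uniformly in $s\le t\le T$. For this family the integral in \eqref{linear} vanishes:
\begin{equation}\label{duhamel}
Y_t^L(\varphi)=Y_0^L(\varphi_0^t)+M_t(\varphi^t)+e_t(\varphi^t).
\end{equation}

Suppose that $\mu_0=\psi_0$. Lemmas \ref{lemrep} and \ref{lemlocal} give
\begin{equation}\label{initial}
\E\,Y_0^L(\varphi)^2\le C(1+L^{d-4})\|\varphi\|_\infty^2 .
\end{equation}
Also, $\E M_t(\varphi^t)^2\le C_\varphi$. Inserting these bounds and \eqref{error} into \eqref{duhamel} proves \eqref{rate}; for $d=1$ we use $e^{CK}L^{-1}\le CL^{-1/2}$. This completes the proof of Theorem \ref{thmentropy}.

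\subsection{Proof of Theorem \ref{thmfluct}}
For $d\le3$ we have $(d-2)_+<d/2$. Condition (1) therefore gives $L^{-d/2}\mathcal E_L\to0$, so the errors in \eqref{linear} and \eqref{duhamel} vanish in the limit.

\emph{Step 1: the brackets.} Let $|\theta|\le1$ and $0<\beta\le1$. Apply \eqref{entineq} and Lemma \ref{lemrep} to $\beta$ times the absolute value of the centred variable $\langle\omega,\theta\rangle$. With Lemma \ref{lemlocal}, this gives
$$\E\Big|L^{-d}\langle\omega_s,\theta\rangle-\int\rho_s\theta\Big|\le\frac{H(\mu_s\mid\psi_s)+\log2}{\beta L^d}+C\beta+CL^{-2}.$$
For $\beta=L^{-d/4}$, the right side tends to zero uniformly in $s$ and $\theta$.

\emph{Step 2: finite-dimensional laws.} A finite linear combination of the martingale terms in \eqref{duhamel} has the form $M_T(f)$, with $f$ deterministic and piecewise smooth in time. By Step 1, its bracket converges in probability to
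$$q=2\int_0^T\!\!\int\rho_s|\nabla f_s|^2\,ds .$$
Stop the martingale $\exp(iM(f)+\frac12\langle M(f)\rangle)$ when the bracket reaches $q+1$. It is then bounded, and we conclude that $\E[e^{iM_T(f)}\mid\omega_0]\to e^{-q/2}$ in $L^1$. So the martingale terms converge jointly to the stochastic integrals in \eqref{mild}, and they are asymptotically independent of $Y_0^L$. By condition (3), the finite-dimensional laws converge to those of \eqref{mild}.

\emph{Step 3: tightness.} By Mitoma's theorem \cite{Mit}, it suffices to prove that $Y^L(\varphi)$ is tight in $C([0,T];\R)$ for each smooth $\varphi$. Use \eqref{linear} with $\varphi$ independent of time. The martingale is tight, because its bracket is Lipschitz with constant $C_\varphi|\omega_0|/L^d$, and this constant has bounded mean.

Now apply \eqref{duhamel} to the test functions $P'(\rho_s)\Delta\varphi$. By condition (2), the integrand $Y_s^L(P'(\rho_s)\Delta\varphi)$ is the sum of a term bounded in $L^2$ and a term tending to zero in $L^1$, both uniformly in $s$. The time integral of the first term is bounded in probability in $C^{1/2}([0,T])$. That of the second tends to zero uniformly, in probability. This proves tightness.

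\emph{Step 4: local Gibbs initial data.} If $\mu_0=\psi_0$, then $H_0=0$, and condition (2) follows from \eqref{initial}. By Lemma \ref{lemlocal}, $Y_0^L(\varphi)$ has mean $O(L^{d/2-2})$ and variance $\int p''(\lambda_0)\varphi^2+O(1/L)$. By the Mayer expansion, each cumulant of $\langle\omega_0,\varphi\rangle$ is $O(L^d)$. Hence the cumulants of $Y_0^L(\varphi)$ of order at least three tend to zero. This gives condition (3) with the stated Gaussian limit. \qed

\section{Concluding remarks}

The argument leaves several questions open.
\begin{enumerate}
\item For $d\ge4$, the bound $L^{d-2+o(1)}$ is no longer $o(L^{d/2})$. A central limit theorem would require controlling the fluctuations of the integral in Proposition \ref{propBG}, and not only its size.
\item The factor $e^{C\sqrt{\log L}}$ comes from the truncation at level $K$. We expect that it can be removed, apart from a logarithm in dimension two, as in \cite{JM}.
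\item Lemma \ref{lemrep} needs only $z_*C_V<1$. The smaller threshold in Assumption \ref{ass} is used for the Mayer expansion. It would be interesting to cover every activity at which the Gibbs measure is strongly mixing.
\item For hard spheres or Lennard-Jones potentials, the conditional density vanishes near every particle, so \eqref{twosided} fails. The transport inequality would then have to be proved on the vacant set.
\end{enumerate}

\end{document}
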